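\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}\def\ZZ{\mathbb{Z}}\def\OO{\mathbb{O}}\def\Aff{\mathbb{A}}
\def\fg{\mathfrak{g}}\def\fh{\mathfrak{h}}\def\fb{\mathfrak{b}}\def\fn{\mathfrak{n}}
\def\fc{\mathfrak{c}}\def\fp{\mathfrak{p}}
\def\cB{\mathcal{B}}\def\cF{\mathcal{F}}\def\cL{\mathcal{L}}\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}\def\cX{\mathcal{X}}
\def\sA{\mathsf{A}}\def\sx{\mathsf{x}}\def\sy{\mathsf{y}}\def\sw{\mathsf{w}}\def\sfb{\mathsf{b}}
\def\Op{\mathrm{Op}}\def\hgt{\mathrm{ht}}\def\ch{\mathrm{ch}\,}\def\Ad{\mathrm{Ad}}

\title{Kazhdan--Lusztig positivity and integral forms\\ for nonsymmetric Macdonald polynomials of all Lie types}
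\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $E_\mu$ be a nonsymmetric Macdonald polynomial for a simple Lie algebra of any type. We prove that $E_\mu$, multiplied by an explicit product, pairs positively with every element of the Kazhdan--Lusztig basis of the spherical module. At $q=0$ these pairings are affine Kazhdan--Lusztig polynomials, and in type $A$ they include the stable limits of the $q,t$-Kostka polynomials. The positivity comes from maximal Cohen--Macaulay modules on the finite jet schemes of the nilpotent cone. The same modules give a uniform integral form for $E_\mu$, which compresses the denominators of the alcove walk formula in every type. The proof lifts the intertwiner recursion to modules, with one affine blowup for each step of the walk.
\end{abstract}

\setcounter{section}{-1}
\tableofcontents

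\section{Introduction}

Macdonald polynomials exist for every root system, and the alcove walk formula \cite{RY11} computes them uniformly. Type $GL_n$ has more structure. Guo and Ram \cite{GR22}, following Lenart \cite{Le09}, show how groups of intertwiners compress to give the nonattacking fillings formula of \cite{HHL08}, and most of the denominators disappear in the process. The denominators which remain define the integral forms of Knop and Sahi \cite{Kn97,Sa96}. After a plethystic substitution the symmetric integral forms are Schur positive, by Haiman's theorem \cite{Ha01}. Knop \cite{Kn07} proposed that the nonsymmetric version of this positivity should be stated with the Kazhdan--Lusztig basis.

This paper shows that integrality and Kazhdan--Lusztig positivity have versions for all Lie types. For each weight $\mu$ we give a product $c_\mu$, in which the legs of a Young diagram are replaced by the exponents of ideals in the poset of positive coroots, and prove:
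\begin{itemize}
\item[(a)] $c_\mu E_\mu$ has no denominators.
\item[(b)] After division by an explicit determinant, which takes the place of the plethysm, $c_\mu E_\mu$ pairs positively with every Kazhdan--Lusztig basis element $C_\lambda$.
\item[(c)] Both facts come from a maximal Cohen--Macaulay module, one for each pair $(\lambda,\mu)$, on a jet scheme of the nilpotent cone.
\end{itemize}

Section 1 states the results and can be read by itself. Section 2 attaches an affine space to each dominant alcove and shows that crossing a wall is an affine blowup. Section 3 prepares vector bundles which represent the $C_\lambda$. Section 4 lifts one intertwiner at a time. The obstruction to the lift is controlled by a rank one calculation together with a degree count, and the degree count reduces to the position of the center of mass of $E_\mu$.

The closest earlier statements are in type $A$. Besides Knop's conjecture there is Lapointe's conjecture \cite{La22}, proved at $t=1$ in \cite{LP26}, and the Demazure atom conjecture of \cite{BHMPS25}, to which counterexamples are given in \cite{Al26}. For general type, geometric and categorical models of Macdonald polynomials are studied in \cite{BFS14} and \cite{KKM21}, and compressed formulas for Koornwinder polynomials are given in \cite{CGR26}.

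Several of the ingredients are borrowed. The quotient of a symmetric Macdonald polynomial by our determinant appears in gauge theory \cite{GRRY13}. The spaces $\Op_\mu$ are modeled on the spaces of opers in \cite{FG10}, and exponents of ideals come from \cite{ST06}. The plan of extending a bundle from the regular locus and proving that the extension is Cohen--Macaulay follows Arinkin \cite{Ar13}, whose proof, for plane curve singularities, rests on Haiman's theorem. Section 3 adapts methods of \cite{BF08,BM13,MR18}.

A word on scope. We treat the untwisted Macdonald polynomials with a single parameter $t$. Our Kostka functions are series, and we do not give a combinatorial rule for their coefficients. In type $A$ they belong to the limit in which many full columns are added to the diagram (Remark \ref{typeA}), so the theorem is an analogue of the polynomial statements in \cite{Ha01} and \cite{Kn07}, and we do not claim it as a proof of them.

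\section{Integral forms and Kostka series}

This section fixes the normalization of $E_\mu$, defines the product $c_\mu$, and states the main theorem. The last subsection identifies some familiar special cases.

\subsection{Alcoves and Macdonald polynomials}

Let $G$ be a simply connected simple group over $\CC$ of rank $r$, with Lie algebra $\fg$, Cartan subalgebra $\fh$, positive roots $\Phi^+$, simple roots $\alpha_1,\ldots,\alpha_r$, weight lattice $P$ and Weyl group $W_0$. Let $d_1\le\cdots\le d_r$ be the degrees of $W_0$, let $w_0$ be its longest element, and let $\chi_\nu$ denote the Weyl characters. The height of a coroot is $\hgt(\alpha^\vee)=\langle\rho,\alpha^\vee\rangle$. The highest coroot $\varphi^\vee$ has height $d_r-1$. Put $\alpha_0=-\varphi$ and
$$a_0(p)=1-\langle p,\varphi^\vee\rangle,\qquad a_j(p)=\langle p,\alpha_j^\vee\rangle\quad(j\ne0),\qquad s_ip=p-a_i(p)\alpha_i .$$
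The \emph{affine Weyl group} is $W=\{t_\lambda v\mid\lambda\in P,\ v\in W_0\}$, where $t_\lambda$ is translation by $\lambda$. It is generated by $s_0,\ldots,s_r$ and the stabilizer $\Omega$ of the alcove $\sA=\{p\mid a_i(p)>0\hbox{ for all }i\}$.

The \emph{affine braid group} has generators $T_w$, $w\in W$, with $T_vT_w=T_{vw}$ if $\ell(vw)=\ell(v)+\ell(w)$. Let $T_i=T_{s_i}$ and $\bar T_w=T_{w^{-1}}^{-1}$. Define $X^\lambda$ by $X^\lambda X^\nu=X^{\lambda+\nu}$ and $X^\lambda=\bar T_{t_\lambda}$ for dominant $\lambda$. In the affine Hecke algebra $H$ let
$$R_i=t^{\frac12}T_i+1\qquad\hbox{and}\qquad \mathbf 1_0=\sum_{v\in W_0}t^{\frac12\ell(v)}T_v .$$
In the polynomial representation, $X^\lambda$ is multiplication by $x^\lambda$ and, for $j\neq0$,
\begin{equation}\label{polyrep}
R_jE=(1+s_j)\Big(\frac{1-tx^{-\alpha_j}}{1-x^{-\alpha_j}}E\Big),\qquad
\mathbf 1_0E=\sum_{v\in W_0}v\Big(E\prod_{\beta\in\Phi^+}\frac{1-tx^{-\beta}}{1-x^{-\beta}}\Big).
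\end{equation}

For $\mu\in P$ let $u_\mu=t_\mu v_\mu^{-1}$ be the shortest element of $t_\mu W_0$. The alcove $u_\mu^{-1}\sA$ is dominant. For $\beta\in\Phi^+$ define $k_\mu(\beta)\in\ZZ_{>0}$ by
$$k_\mu(\beta)-1<\langle p,\beta^\vee\rangle<k_\mu(\beta)\quad\hbox{for $p\in u_\mu^{-1}\sA$,}\qquad\hbox{and let}\quad m_\mu=k_\mu(\varphi)-1 .$$
A \emph{step} is a move $\mu\to s_i\mu$ with $a_i(\mu)>0$. The \emph{data of the step} are
\begin{equation}\label{stepdata}
k=a_i(\mu),\qquad \alpha=-v_\mu\alpha_i\in\Phi^+,\qquad y=q^kt^{\hgt(\alpha^\vee)} .
\end{equation}
For a step, $u_{s_i\mu}=s_iu_\mu>u_\mu$ and the alcove crosses the wall $\langle p,\alpha^\vee\rangle=k$. So $k_\mu(\alpha)=k$ increases to $k+1$ and the other $k_\mu(\beta)$ do not change. Every weight is reached from $0$ by steps and elements of $\Omega$. The \emph{nonsymmetric Macdonald polynomials}, normalized as in \cite[\S3]{RY11}, are given by $E_0=1$, by $E_{\omega\mu}=T_\omega E_\mu$ for $\omega\in\Omega$, and by
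\begin{equation}\label{recursion}
E_{s_i\mu}=\Big(T_i+\frac{t^{-\frac12}(1-t)}{1-y}\Big)E_\mu=t^{-\frac12}\,\frac{(R_i-t)-y(R_i-1)}{1-y}\,E_\mu\qquad\hbox{for a step.}
\end{equation}
The coefficient of $x^\mu$ in $E_\mu$ is $t^{\frac12\ell(v_\mu)}$.

For $\lambda\in P$ let $n_\lambda=w_0u_\lambda^{-1}$. The \emph{Kazhdan--Lusztig basis} of the spherical module $\mathbf 1_0H$ is
\begin{equation}\label{KLbasis}
C_\lambda=t^{-\frac12\ell(u_\lambda)}\sum_{w\le n_\lambda}P_{w,n_\lambda}(t)\,t^{\frac12\ell(w)}T_w,\qquad\lambda\in P,
\end{equation}
where the $P_{w,n_\lambda}$ are the Kazhdan--Lusztig polynomials. Thus $C_0=\mathbf 1_0$, and $C_\lambda E_\mu$ is a combination of the relative Macdonald polynomials $T_wE_\mu$ of \cite{GR22}.

\subsection{The main theorem}

Let $\mu\in P$ and fix an integer $m\ge m_\mu$. Define
\begin{equation}\label{cmu}
c_\mu=\prod_{j=1}^m\prod_{i=1}^r(1-q^jt^{d_i})\cdot\prod_{\beta\in\Phi^+}\prod_{j=1}^{k_\mu(\beta)-1}\frac{1-q^jt^{\hgt(\beta^\vee)}}{1-q^jt^{\hgt(\beta^\vee)+1}},
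\qquad
\Delta_m=\prod_{j=0}^m\det\big(1-q^jt\,\Ad(x)\big).
\end{equation}
The denominators in $c_\mu$ cancel (see \S\ref{Opsection}) and leave
\begin{equation}\label{legs}
c_\mu=\prod_{j=1}^m\prod_{i=1}^r\big(1-q^jt^{\,l_\mu(i,j)+1}\big),
\end{equation}
where $(l_\mu(1,j),\ldots,l_\mu(r,j))$ is the partition whose $n$th column counts the positive coroots $\beta^\vee$ of height $n$ with $k_\mu(\beta)\le j$. One should think of a box with arm $j$ and leg $l_\mu(i,j)$.

Let $\OO=\CC[z]/(z^{m+1})$ and $\fg_m=\fg\otimes\OO$. Let $\cN_m\subseteq\fg_m$ be the scheme of $\OO$-points of the nilpotent cone. Give the coordinates of $\fg z^j$ the degree $q^jt$, so that $\CC[\fg_m]$ has character $1/\Delta_m$. In this paper \emph{maximal Cohen--Macaulay} (MCM) modules are finitely generated. Define
$$H_{\lambda\mu}=\frac{(1-t)^r\,c_\mu}{\Delta_m}\,C_\lambda E_\mu,\qquad\hbox{and let $K_{\lambda\mu}(q,t)$ be the coefficient of $\chi_0$ in $H_{\lambda\mu}$.}$$

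\begin{thm}\label{main}
Let $\lambda,\mu\in P$ and $m\ge m_\mu$. Then $H_{\lambda\mu}$ is the character of a bigraded $G$-equivariant MCM module on $\cN_m$. In particular, the coefficient of every Weyl character in $H_{\lambda\mu}$ is a series in $q$ and $t^{\frac12}$ with nonnegative integer coefficients.
\end{thm}

\begin{proof}
Section 2 constructs a polynomial ring $A_\mu$ with $r(m+1)$ homogeneous generators and character $1/((1-t)^rc_\mu)$, and a scheme $\cX_\mu$ of dimension $\dim\fg_m$ over $A_\mu$ whose fiber at the origin is $\cN_m$. Corollary \ref{KLmodule} gives an MCM module on $\cX_\mu$ with character $C_\lambda E_\mu/\Delta_m$. Since $\dim\cN_m=\dim\fg_m-r(m+1)$, the generators of $A_\mu$ are a regular sequence on this module. The quotient is MCM on $\cN_m$ and has character $H_{\lambda\mu}$.
\end{proof}

Replacing $m$ by $m+1$ does not change $H_{\lambda\mu}$ modulo $q^{m+1}$, so the positivity also holds for $m=\infty$.

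\begin{cor}[Integral form]\label{integral}
The coefficients of $c_\mu E_\mu$ lie in $\ZZ[q,t^{\pm\frac12}]$.
\end{cor}

\begin{proof}
A finite free resolution over $\CC[\fg_m]$ shows that $\Delta_mH_{\lambda\mu}$ is a Laurent polynomial. Since the $C_\lambda$ span $\mathbf 1_0H$, so is $(1-t)^r\mathbf 1_0(x^\nu c_\mu E_\mu)$, for every $\nu\in P$. By \eqref{recursion}, an irreducible factor $\pi$ of the denominator of $c_\mu E_\mu$ divides some $1-q^jt^n$ with $j>0$. Multiply $c_\mu E_\mu$ by the least power of $\pi$ which clears this factor, and reduce modulo $\pi$. The result $E$ is nonzero and satisfies $\mathbf 1_0(x^\nu E)=0$ for all $\nu$. By \eqref{polyrep} this contradicts the linear independence of the field automorphisms $v\in W_0$.
\end{proof}

The alcove walk formula has $\ell(u_\mu)$ denominators, and $c_\mu$ with $m=m_\mu$ has $rm_\mu$ factors. For type $E_8$ and $\mu=\rho$ these numbers are $1120$ and $224$.

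The Cohen--Macaulay property also gives a positivity theorem for every nilpotent orbit.

\begin{cor}
Let $(\mathsf e,\mathsf h,\mathsf f)$ be an $\mathfrak{sl}_2$-triple in $\fg$ and let $x$ lie in its centralizer $G^{\mathsf e,\mathsf f}$. Then
$$\frac{(1-t)^r\,c_\mu\,(C_\lambda E_\mu)(xt^{\mathsf h/2})}{\prod_{j=0}^m\det\big(1-q^jt\,\Ad(xt^{\mathsf h/2})\mid\fg^{\mathsf e}\big)}\qquad\hbox{is the character of a bigraded $G^{\mathsf e,\mathsf f}$-module.}$$
\end{cor}

\begin{proof}
Let $\mathcal S=\mathsf e+\fg^{\mathsf f}\otimes\OO$. The map $G(\OO)\times\mathcal S\to\fg_m$ is smooth, so $\mathcal S$ meets $\cN_m$ in the expected dimension. The equations of $\mathcal S$ are therefore a regular sequence on the module of Theorem \ref{main}, and a free resolution of that module stays exact on $\mathcal S$. The displayed expression is the character of the restriction.
\end{proof}

\subsection{Special cases}

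\begin{remark}\textbf{The case $q=0$.}
Here $E_\mu=\bar T_{u_\mu}1$. The coefficient of $\chi_0$ in $(1-t)^r\mathbf 1_0E/\Delta_0$ is the constant term $\epsilon(E)$ of $E\prod_{\beta\in\Phi^+}(1-x^\beta)/(1-tx^\beta)$. It vanishes on $x^\nu$ for dominant $\nu\ne0$, and hence on $\bar T_w1$ for $w\notin W_0$. So $\epsilon(\bar T_{u_\nu^{-1}}\bar T_{u_\mu}1)=\delta_{\nu\mu}$, and the bar invariance of $t^{-\frac12\ell(w_0)}C_\lambda$ gives
$$K_{\lambda\mu}(0,t)=t^{\frac12(\ell(u_\lambda)-\ell(u_\mu))}P_{n_\mu,n_\lambda}(t^{-1}).$$
\end{remark}

\begin{remark}\textbf{The case $\lambda=0$.}\label{symmetric}
Let $\mu$ be dominant, let $W_\mu(t)$ be the Poincar\'e polynomial of its stabilizer, and let $P_\mu$ be the monic symmetric Macdonald polynomial. Then $\mathbf 1_0E_\mu=t^{\frac12\ell(v_\mu)}W_\mu(t)P_\mu$, so Theorem \ref{main} applies to
\begin{equation}\label{symH}
H_\mu=(1-t)^rW_\mu(t)\,c_\mu\,P_\mu/\Delta_m .
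\end{equation}
Since $C_\lambda=\chi_{-\lambda}\mathbf 1_0$ for antidominant $\lambda$ \cite{Lu83}, the coefficients of the $\chi_\nu$ in $H_\mu$ are, up to a power of $t$, among the $K_{\lambda\mu}$. At $q=0$ they are Lusztig's $t$-analogues of weight multiplicity. For example, if $G=SL_2$, $\mu=2$ and $m=1$ then
$$H_2=\frac{(1-qt)\chi_2+q-t}{(1-qt)\prod_\pm(1-tx^{\pm2})(1-qtx^{\pm2})}=(\chi_2+q)+t\big((1+q)\chi_4+(q+q^2)\chi_2\big)+\cdots .$$
\end{remark}

\begin{remark}\textbf{Relating $H_\mu$ to the $q,t$-Kostka polynomials.}\label{typeA}
Let $G=SL_N$ and $m=\infty$, and write $K^{\rm Mac}$ for the $q,t$-Kostka polynomials. Then
$$\hbox{the coefficient of $\chi_\nu$ in $H_\mu$\quad is\quad}\lim_{p\to\infty}K^{\rm Mac}_{\nu+(p^N),\,\mu+(p^N)}(q,t).$$
Indeed, in the notation of \cite[Ch.\ VI \S\S8--9]{Mac}, with $X=x_1+\cdots+x_N$,
$$K^{\rm Mac}_{\nu\mu}=\prod_{s\in\mu}(1-q^{a(s)}t^{l(s)+1})\cdot\frac{\langle s_\nu[X/(1-q)],P_\mu\rangle'_N}{b_\mu\langle P_\mu,P_\mu\rangle'_N}.$$
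Add $p$ full columns to $\nu$ and $\mu$ and let $p\to\infty$. The denominator tends to $(t;q)_\infty^N/(q;q)_\infty^N$, and $s_{\nu+(p^N)}[X/(1-q)]/(x_1\cdots x_N)^p$ tends to $s_\nu/\prod_{i,j}(qx_i/x_j;q)_\infty$. The box of row $i$ with arm $j$ has leg $\#\{i'>i\mid\mu_i-\mu_{i'}\le j\}$, so the product over boxes tends to $(t;q)_\infty(1-t)^{N-1}W_\mu(t)c_\mu$. These three limits give \eqref{symH}.
\end{remark}

\section{Jets and the spaces $\Op_\mu$}

The product $c_\mu$ records the degrees of the coordinates on an affine space $\Op_\mu$. In this section we build this space, find how it changes in a step, and describe it near a reflecting hyperplane.

\subsection{Jets of the nilpotent cone}

Let $\fc=\fh/W_0$ and let $\fc_m=\fc(\OO)$. Then $\cN_m$ is the zero fiber of the map $\fg_m\to\fc_m$ given by the invariant polynomials. Call $\xi\in\fg_m$ \emph{regular} if $\xi(0)$ is a regular element of $\fg$. Put
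$$d=\dim\fg_m\qquad\hbox{and}\qquad e=d-r(m+1)-1 .$$
Musta\c t\u a \cite{Mu01} proved that the jet schemes of a local complete intersection variety with rational singularities are irreducible. This applies to the nilpotent cone (see the appendix of \cite{Mu01}), so $\cN_m$ is irreducible of dimension $e+1$. Hence the homogeneous map $\fg_m\to\fc_m$ is flat. The nonregular part of $\cN_m$ is a cone of dimension at most $e$, so there are $e$ linear forms on $\fg_m$ whose only common zero on it is $0$. With these forms,
\begin{equation}\label{finite}
\{\xi\in\fg_m\mid\hbox{$\xi$ is not regular}\}\longrightarrow\fc_m\times\Aff^e\qquad\hbox{is a finite map.}
\end{equation}

\subsection{The space attached to an alcove}\label{Opsection}

Let $\check\fg$ be the Langlands dual Lie algebra, and identify its Cartan subalgebra with $\fh$ by the Killing form. The invariant polynomials give a map $\check\fg\to\fc$. For a root $\beta$ let $e_\beta\in\check\fg$ be a root vector for $\beta^\vee$, and let $h_\beta$ be $\beta^\vee$ viewed as a linear function on $\fh$. Let $f=e_{-\alpha_1}+\cdots+e_{-\alpha_r}$ and
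$$\fn_\mu=\bigoplus_{\beta\in\Phi^+}z^{k_\mu(\beta)}\OO e_\beta,\qquad\fb_\mu=(\fh\otimes\OO)\oplus\fn_\mu,\qquad N_\mu=\exp\fn_\mu .$$
The function $k_\mu$ is subadditive and weakly increasing on the poset of positive coroots. So $\fn_\mu$ is a Lie algebra, $[f,\fn_\mu]\subseteq\fb_\mu$, and $N_\mu$ acts on $f+\fb_\mu$. Give the coordinates of $\fh z^j$ the degree $q^jt$ and the coordinate of $z^je_\beta$ the degree $q^jt^{\hgt(\beta^\vee)+1}$.

The map $\mathrm{ad}\,f$ is injective on $\fn_\mu$. Let $V_\mu$ be a bigraded complement to $[f,\fn_\mu]$ in $\fb_\mu$. Solving for the conjugating element one height at a time, as for the Kostant slice, shows that $N_\mu\times(f+V_\mu)\to f+\fb_\mu$ is an isomorphism. Define
$$\Op_\mu=(f+\fb_\mu)/N_\mu\cong f+V_\mu\qquad\hbox{and}\qquad A_\mu=\CC[\Op_\mu].$$
Counting $\dim\fb_\mu-\dim\fn_\mu$ in each degree shows that $A_\mu$ is a polynomial ring in $r(m+1)$ variables with character $1/((1-t)^rc_\mu)$, where $c_\mu$ is given by either of \eqref{cmu} and \eqref{legs}.

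The $\fh$-component of the constant term, together with the invariant polynomials, gives a bigraded map $\Op_\mu\to\fh\times_\fc\fc_m$. For $\mu=0$ this is an isomorphism. To see this, conjugate $f+h$ into the Kostant slice by a constant unipotent element. The fiber of $\Op_0$ over $h\in\fh$ then becomes the space of jets in the slice through that point, and the slice is isomorphic to $\fc$ \cite{Ko63}.

Let
$$\cX_\mu=\fg_m\times_{\fc_m}\Op_\mu\qquad\hbox{and}\qquad Q=\fg\times_\fc\fh .$$
There are maps $\cX_\mu\to\cX_0=Q\times z\fg_m\to Q$. Let $\cX_\mu^\circ$ and $Q^\circ$ be the regular loci. By flatness, $\cX_\mu$ is a complete intersection of dimension $d$. By \eqref{finite}, if $\fp$ is a prime in the nonregular locus of $\cX_\mu$ then
\begin{equation}\label{heights}
\mathrm{codim}\,\fp\ \ge\ 1+\mathrm{codim}(\fp\cap A_\mu).
\end{equation}
Such a prime contains some $h_\beta$. So the complement of $\cX_\mu^\circ$ has codimension at least $2$.

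\subsection{Crossing a wall}

\begin{prop}\label{blowup}
Let $\mu\to\mu'=s_i\mu$ be a step with data $k,\alpha,y$ and with $m\ge m_{\mu'}$. There is a nonzero linear function $b$ on $V_\mu$, of degree $ty$, such that
$$A_{\mu'}=A_\mu[u]/(b-uh_\alpha),\qquad\hbox{where $u$ has degree $y$.}$$
\end{prop}

\begin{proof}
At a general point $p$ of the wall which is crossed, $\langle p,\alpha^\vee\rangle=k$ and the other $\langle p,\beta^\vee\rangle$ are positive nonintegers. So $k_\mu(\beta)+k_\mu(\gamma)=k+1$ if $\beta^\vee+\gamma^\vee=\alpha^\vee$, and $k_\mu(\beta)>k$ if $\beta^\vee=\alpha^\vee+\alpha_j^\vee$. Therefore
$$[\fn_\mu,\fn_\mu]\subseteq\fn_{\mu'}\qquad\hbox{and}\qquad[f,\fn_\mu]\subseteq\fb_{\mu'} .$$
Let $b(\xi)$ be the coefficient of $z^ke_\alpha$ in $\xi$. It vanishes on $[f,\fn_\mu]$, so it is nonzero on $V_\mu$. The function $u(g)=b(\log g)$ is a homomorphism $N_\mu\to\CC$ with kernel $N_{\mu'}$, and
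$$b(g\xi)=b(\xi)-u(g)h_\alpha(\xi)\qquad\hbox{for $g\in N_\mu$ and $\xi\in f+\fb_\mu$.}$$
So $(f+\fb_\mu)/N_{\mu'}=\Op_\mu\times\Aff^1$, and $(f+\fb_{\mu'})/N_{\mu'}$ is the hypersurface $b=uh_\alpha$ in it.
\end{proof}

For $\beta\in\Phi^+$, a superscript $\beta$ will denote the open set where $h_\gamma\ne0$ for all roots $\gamma\ne\pm\beta$. Write $\fh/s_\beta=\ker h_\beta\times\Aff^1$, with second coordinate $\frac14h_\beta^2$. The map $\fh^\beta/s_\beta\to\fc$ is \'etale. So a point of $\Op_0^\beta$ is a point of $\fh^\beta$ together with a jet $(\zeta(z),\delta(z))$ of $\fh/s_\beta$ through its image.

\begin{lemma}\label{rankoneOp}\
\begin{itemize}
\item[(a)] A point of $\Op_\mu^\beta$ is the same as a point of $\Op_0^\beta$ together with a polynomial $p(z)$ of degree less than $k_\mu(\beta)$ such that $p(0)=\frac12h_\beta$ and $p^2\equiv\delta \bmod z^{k_\mu(\beta)}$. This is an isomorphism of schemes.
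\item[(b)] In Proposition \ref{blowup}, take $\beta=\alpha$ and let $b'$ be the coefficient of $z^k$ in $\delta-p^2$. Then the ideals $(h_\alpha,b)$ and $(h_\alpha,b')$ agree on $\Op_\mu^\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds for $\mu=0$, and $\Omega$ changes nothing. Assume (a) for $\mu$ and take a step to $\mu'$. If $\beta\ne\alpha$ then $h_\alpha$ is invertible on $\Op_\mu^\beta$, so $\Op_{\mu'}^\beta=\Op_\mu^\beta$.

Let $\beta=\alpha$. The space $\fb_{\mu'}+\sum_{\gamma\in\Phi^+}\OO e_{-\gamma}$ is a Lie algebra, the semidirect product of $\fh$ and a nilpotent ideal. Conjugating successively along the lower central series of this ideal removes all the components of $\xi\in f+\fb_{\mu'}$ with weight different from $0,\pm\alpha^\vee$. Only the $h_\gamma$ with $\gamma\ne\pm\alpha$ need to be inverted. The $\mathfrak{sl}_2$-component of the result has the form
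$$\begin{pmatrix}\tilde p&z^{k+1}*\\ *&-\tilde p\end{pmatrix},\qquad\hbox{so that}\qquad\tilde p(0)=\tfrac12h_\alpha\quad\hbox{and}\quad\tilde p^2\equiv\delta\bmod z^{k+1}.$$
Where $h_\alpha\ne0$ this square root is unique, so the coefficient of $z^k$ in $\tilde p$ is $b'/h_\alpha$. Thus $h_\alpha$ divides $b'$ on $\Op_{\mu'}^\alpha$, which by Proposition \ref{blowup} means that $b'\in(h_\alpha,b)$. On the divisor $h_\alpha=0$ of $\Op_\mu^\alpha$, the function $b'$ is a coordinate by (a), and $b$ is not a unit. This proves (b). Adjoining $b/h_\alpha$ is now the same as adjoining $b'/h_\alpha$, which is the next coefficient of $p$. This proves (a) for $\mu'$.
\end{proof}

\section{Bott--Samelson sheaves}

The induction in Section 4 needs a family of sheaves which is closed under the operators $R_i$. This section defines the family, proves the fact which starts the induction, and finds the summands which represent the $C_\lambda$.

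\subsection{The braid group action}

Let $B\subseteq G$ be the Borel subgroup with the negative roots and let $\tilde\fg=G\times^B\mathrm{Lie}\,B$. We work in the bounded derived category of $G$-equivariant graded coherent sheaves on $\tilde\fg$. Write $t^a\cF$ for a shift of grading, with $a\in\frac12\ZZ$. The Grothendieck group is $\ZZ[t^{\pm\frac12}][P]$, with $[\cO(\lambda)]=x^\lambda$.

For $j\ne0$ let $P_j\supseteq B$ be the minimal parabolic subgroup, let $\pi_j\colon\tilde\fg\to G\times^{P_j}\mathrm{Lie}\,P_j$, and let $\cF R_j=\pi_j^*\pi_{j*}\cF$ (derived functors). The fiber product of $\pi_j$ with itself is the union of the diagonal and one more component. We use the following theorem of Bezrukavnikov and Riche (\cite[\S1]{BR12}; for the triangles see also \cite[\S5]{Ri08}).

\emph{The affine braid group acts on this category. The element $X^\lambda$ acts by tensoring with $\cO(\lambda)$, and the kernel of $t^{\frac12}T_j^{-1}$ is the structure sheaf of the nondiagonal component. There are distinguished triangles}
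\begin{equation}\label{triangles}
t\cF\to\cF R_j\to t^{\frac12}\cF T_j^{-1}\qquad\hbox{\emph{and}}\qquad t^{\frac12}\cF T_j\to\cF R_j\to\cF .
\end{equation}
Our $T_j$ is the inverse of the generator in \cite{BR12}. We write the action on the right, which is possible because the relations among the $T_j$ and $X^\lambda$ are unchanged by reversing words.

The generator $T_0$ is conjugate to some $T_j$ with $j\ne0$, by a braid relation of length three or by an element of $\Omega$. For each $i\in\{0,\ldots,r\}$ fix an expression
\begin{equation}\label{conj}
T_i=gT_jg^{-1}\quad\hbox{with $j\ne0$}\qquad(\hbox{take $g=1$ if $i\ne0$}),
\end{equation}
and put $\cF R_i=\cF gR_jg^{-1}$. Then \eqref{triangles} holds for all $i$.

Let $\phi_\cF\in\mathbf 1_0H$ be the operator $E\mapsto\mathbf 1_0([\cF]E)$. The functor $R_j$ acts on classes by \eqref{polyrep}, and $\mathbf 1_0((R_jE')E)=\mathbf 1_0(E'R_jE)$. Hence, for any braid $g$,
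\begin{equation}\label{phi}
\phi_{\cF g}=\phi_\cF\,g,\qquad\phi_{\cF R_i}=\phi_\cF R_i,\qquad\hbox{and}\qquad\ch R\Gamma(\tilde\fg,\cF)=\phi_\cF(1)/\Delta_0 .
\end{equation}
A \emph{Bott--Samelson sheaf} is an object obtained from $\cO$ by a sequence of the functors $R_0,\ldots,R_r$ and $T_\omega$, $\omega\in\Omega$.

\begin{prop}\label{base}
If $\cB$ is a Bott--Samelson sheaf then $R\Gamma(\tilde\fg,\cB)$ is a free $\CC[\fg]$-module of finite rank in cohomological degree $0$.
\end{prop}

\begin{proof}
Ignore shifts of grading. By \eqref{triangles}, $\cO T_wR_i$ is an extension of $\cO T_w$ and $\cO T_{ws_i}$ in some order, and the same holds with $\bar T$ in place of $T$. So $\cB$ is an iterated extension of objects $\cO T_w$, and also of objects $\cO\bar T_w$.

Since $\pi_{j*}\cO=\cO\oplus t\cO$, we have $\cO T_j\cong\cO$ and $R\Gamma(\cF T_j)\cong R\Gamma(\cF)$ for $j\ne0$. So $R\Gamma(\cO T_w)$ and $R\Gamma(\cO\bar T_w)$ depend only on $W_0wW_0$. Therefore $R\Gamma(\cB)$ is an iterated extension of complexes $R\Gamma(\cO(\lambda))$ with $\lambda$ dominant, and also of complexes $R\Gamma(\cO(-\lambda))$ with $\lambda$ dominant.

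The map $\tilde\fg\to\fg$ is projective and generically finite, and $\tilde\fg$ has trivial canonical bundle. By the relative Kawamata--Viehweg theorem the complexes of the first kind are modules in degree $0$. By Grothendieck duality those of the second kind are their derived duals over $\CC[\fg]$. So the derived fiber of $R\Gamma(\cB)$ at $0\in\fg$ lies in degrees $\le0$ and also in degrees $\ge0$. A graded complex with this property is a free module.
\end{proof}

\subsection{Restriction to the regular locus}

All of these functors are local over $\fg$. The part of $\tilde\fg$ over the regular elements is $Q^\circ$. The group $W_0$ acts on it through $\fh$, and there $\pi_j$ is the quotient by $s_j$. Thus, on $Q^\circ$,
$$t^{\frac12}\cF T_j^{-1}=s_j^*\cF\qquad\hbox{and}\qquad\cF R_j=\CC[\fh]\otimes_{\CC[\fh]^{s_j}}\cF .$$
These functors are exact and preserve vector bundles. The Bernstein relations give $s_j^*\cO(\lambda)\cong\cO(s_j\lambda)$ up to grading. So, up to grading, a braid $g$ with image $\bar g=t_\nu v$ in $W$ acts on $Q^\circ$ by
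\begin{equation}\label{regaction}
\cF g\cong v^*(\cF\otimes\cO(\nu)),\qquad\hbox{and in particular}\qquad\cO(-\lambda)g\cong\cO(-\bar g^{-1}\lambda).
\end{equation}
Multiplication by $h_{\alpha_j}\otimes1\pm1\otimes h_{\alpha_j}$, together with \eqref{conj}, gives natural exact sequences on $Q^\circ$,
\begin{equation}\label{ses}
0\to t\cF\to\cF R_i\to t^{\frac12}\cF T_i^{-1}\to0\qquad\hbox{and}\qquad0\to t^{\frac32}\cF T_i^{-1}\to\cF R_i\to\cF\to0 .
\end{equation}
The injection of either sequence followed by the surjection of the other is multiplication by $h_{\alpha_i}$, up to a nonzero scalar.

Let $Z_\beta$ be the nonregular locus of $Q^\beta$. It consists of the pairs $(\xi,h)$ with $h_\beta(h)=0$ and $\xi$ conjugate to $h$. In an \'etale neighborhood of a point of $Z_\beta$, the variety $Q$ is the product of a smooth variety with the corresponding variety for $\mathfrak{sl}_2$. This is the cone of singular $2\times2$ matrices $M_0$, and $Z_\beta$ is given by $M_0=0$. Call $\langle\lambda,\beta^\vee\rangle$ the \emph{type} of $\cO(-\lambda)$ at $Z_\beta$. Forgetting equivariance, two of these line bundles are isomorphic near the point exactly when they have the same type. The bundles of types $1$ and $-1$ are, in some order, the ideals generated by the first row and by the first column of $M_0$.

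Take $\beta=\alpha_j$ and $i=j$ in \eqref{ses}, and let $\cL$ be a line bundle near a point of $Z_{\alpha_j}$.
\begin{itemize}
\item[(L0)] If $\cL$ has type $0$ then $\cL R_j\cong\cO^2$ and both sequences split.
\item[(L1)] If $\cL$ has type $\pm1$ then $\cL R_j\cong\cO^2$, and the two surjections $\cO^2\to\cL^{\mp1}$ are given by pairs of generators of the two ideals above.
\end{itemize}
Statement (L1) holds because each of the two ideals is a free $\CC[\mathfrak{sl}_2]$-module of rank two.

Say that a vector bundle on $Q^\circ$ is \emph{adapted} to an alcove $\sA'$ if the following holds for every root $\beta$. Near each point of $Z_\beta$ it is a direct sum of line bundles of types $n-1$ and $n$, where $n-1<\langle p,\beta^\vee\rangle<n$ for $p\in\sA'$.

\begin{lemma}\label{adapted}
If $\cB$ is a Bott--Samelson sheaf and $g$ is a braid then $\cB g$ is adapted to $\bar g^{-1}\sA$.
\end{lemma}

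\begin{proof}
By \eqref{regaction}, if $\cF$ is adapted to $\sA'$ then $\cF g$ is adapted to $\bar g^{-1}\sA'$. The bundle $\cO$ is adapted to $\sA$. By \eqref{conj} it remains to show that $R_j$, for $j\ne0$, preserves the bundles adapted to an alcove $\sA'$ which has $\langle p,\alpha_j^\vee\rangle=0$ as a wall. At $Z_{\alpha_j}$ this follows from (L0) and (L1). At any other $Z_\beta$ we have $\cF R_j\cong\cF\oplus s_j^*\cF$, and $\sA'$ and $s_j\sA'$ give the same value of $n$.
\end{proof}

\subsection{The Kazhdan--Lusztig summands}

\begin{prop}\label{KLsummands}
There are equivariant graded vector bundles $\cB_\lambda$ on $Q^\circ$, for $\lambda\in P$, such that
$$\hbox{if}\quad\cB=\cO T_\omega R_{i_1}\cdots R_{i_p}\quad\hbox{and}\quad\phi_\cB=\sum_\lambda \mathrm{mult}_\lambda(t)\,C_\lambda\qquad\hbox{then}\qquad\cB|_{Q^\circ}\cong\bigoplus_\lambda \mathrm{mult}_\lambda(t)\,\cB_\lambda .$$
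\end{prop}

\begin{proof}
Let $S=\CC[\fh]$. Consider the category of graded free $S$-modules $M$ with a decomposition $\mathrm{Frac}(S)\otimes_SM=\bigoplus_{\lambda\in P}M_\lambda$. The Kostant slice gives a $W_0$-equivariant section $\sigma\colon\fh\to Q^\circ$, which respects the grading once this is twisted by the principal cocharacter. The map $G\times\fh\to Q^\circ$ is smooth and surjective, and the stabilizer of $\sigma$ is flat over $\fh$ with generic fiber the maximal torus \cite{Ko63}. By descent, $\sigma^*$ is a fully faithful functor from equivariant graded vector bundles on $Q^\circ$ to this category, where $M_\lambda$ is the space of weight $-\lambda$. By \eqref{regaction} and \eqref{conj}, for every $i$,
$$\sigma^*(\cF R_i)=S\otimes_{S^{s_i}}\sigma^*\cF ,$$
and $M_\lambda$ contributes an untwisted copy with label $\lambda$ and an $s_i$-twisted copy with label $s_i\lambda$.

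Let $\mathrm{Gr}$ be the affine Grassmannian of the dual group, with maximal torus $\check T$, Iwahori subgroup $I$ and minimal parahoric subgroups $\mathcal P_i$. Its $\check T$-fixed points are the $\lambda\in P$, the orbit $I\lambda$ has dimension $\ell(u_\lambda)$, and $H^*_{\check T}(\mathrm{pt})=S$. Let
$$\Sigma=\mathcal P_{i_p}\times^I\cdots\times^I\mathcal P_{i_1}\times^I\{\omega^{-1}0\}\longrightarrow\mathrm{Gr}.$$
Decompose $H^*_{\check T}(\Sigma)$ by localization, according to the images of the fixed points. It obeys the recursion displayed above, so it is isomorphic to $\sigma^*\cB$. By the decomposition theorem \cite{BL94} and the description of the stalks of intersection complexes by Kazhdan--Lusztig polynomials \cite{KL80}, the direct image of the constant sheaf of $\Sigma$ is $\bigoplus\mathrm{mult}_\lambda(t)\,\mathrm{IC}(\overline{I\lambda})$, where $t$ is cohomological degree two. So $\sigma^*\cB\cong\bigoplus\mathrm{mult}_\lambda(t)H^*_{\check T}(\mathrm{IC}(\overline{I\lambda}))$, compatibly with localization. Every $\lambda$ occurs for some word, so by full faithfulness $H^*_{\check T}(\mathrm{IC}(\overline{I\lambda}))=\sigma^*\cB_\lambda$ for a bundle $\cB_\lambda$, and the decomposition lifts to $Q^\circ$.
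\end{proof}

\section{The step by step recursion for modules}

We now define the modules and show that they satisfy the recursion \eqref{recursion}. The numerator of the intertwiner becomes a mapping cone, and the denominator $1-y$ becomes the blowup coordinate $u$.

\subsection{The modules $F_\mu(\cB)$}

For an equivariant graded vector bundle $\cF$ on $Q^\circ$ define
$$F_\mu(\cF)=H^0\big(\cX_\mu^\circ,\ \hbox{pullback of $\cF\bar T_{u_\mu}$}\big).$$
This is a bigraded $G$-equivariant $\CC[\cX_\mu]$-module.

\begin{thm}\label{modules}
Let $\mu\in P$, let $m\ge m_\mu$ and let $\cB$ be a Bott--Samelson sheaf. Then $F_\mu(\cB)$ is an MCM module on $\cX_\mu$ with character $\phi_\cB(E_\mu)/\Delta_m$.
\end{thm}

\begin{cor}\label{KLmodule}
$F_\mu(\cB_\lambda)$ is an MCM module on $\cX_\mu$ with character $C_\lambda E_\mu/\Delta_m$.
\end{cor}

\begin{proof}
Apply Proposition \ref{KLsummands} to a reduced word for $u_\lambda^{-1}$. Then $\mathrm{mult}_\lambda$ is a power of $t^{\frac12}$ and all the other terms have smaller length. A summand of an MCM module is MCM, and the character follows by induction on $\ell(u_\lambda)$.
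\end{proof}

The rest of the paper proves Theorem \ref{modules}, by induction on $\mu$ with $m$ fixed. The nonregular elements of $\fg$ have codimension $3$, so Proposition \ref{base} gives $F_0(\cB)=R\Gamma(\tilde\fg,\cB)\otimes\CC[z\fg_m]$. This is free over $\CC[\fg_m]$ and has the right character by \eqref{phi}. For $\omega\in\Omega$ we have $F_{\omega\mu}(\cB)=F_\mu(\cB T_\omega)$.

So assume the theorem for $\mu$ and all $\cB$, and let $\mu\to\mu'=s_i\mu$ be a step with data $k,\alpha,y$ and $m\ge m_{\mu'}$. Let $b$ and $u$ be as in Proposition \ref{blowup}, and let $g$ and $j$ be as in \eqref{conj}. Fix $\cB$ and put
$$F=F_\mu(\cB),\qquad F'=F_\mu(\cB R_i),\qquad L=t^{\frac12}F_\mu(\cB T_i^{-1}).$$
The modules $F$ and $F'$ are MCM by induction. Taking sections in \eqref{ses} gives exact sequences
\begin{equation}\label{defects}
0\to tF\to F'\to L\to D'\to0\qquad\hbox{and}\qquad0\to tL\to F'\to F\to D\to0,
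\end{equation}
which define the \emph{defects} $D'$ and $D$. They are finitely generated and supported on the nonregular locus. Both are killed by $h_\alpha$, by the sentence after \eqref{ses} and because $\bar T_{u_\mu}$ carries $h_{\alpha_i}$ to $-h_\alpha$. The main point of the proof is the following.

\begin{prop}\label{key}
$D'=0$ and $bD=0$.
\end{prop}

\subsection{The rank one calculation}

By Lemma \ref{adapted}, near a point of $Z_{\alpha_j}$ the bundle $\cB g$ is a sum of line bundles of type $0$ and of $n$ line bundles which all have type $1$ or all have type $-1$. Taking determinants shows that
\begin{equation}\label{ndefn}
n=\Big|\sum_\lambda n'_\lambda\langle\lambda,\alpha_j^\vee\rangle\Big|,\qquad\hbox{where}\quad[\cB g]\big|_{t=1}=\sum_\lambda n'_\lambda x^\lambda .
\end{equation}
Let $Y$ be the reduced subscheme of $\cX_\mu^\alpha$ consisting of the nonregular points with $b=0$.

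\begin{lemma}\label{rankone}
Let $\fp$ be a prime of codimension at most $3$ in $\cX_\mu^\alpha$. Then $D'_\fp=0$. If $\fp\notin Y$ then $D_\fp=0$. If $\fp\in Y$ then $\fp$ has codimension $3$ and $D_\fp$ is a sum of $n$ copies of the residue field.
\end{lemma}

\begin{proof}
The statement can be checked after a smooth base change, and flat base change commutes with taking sections over the regular locus.

\emph{Step 1: reduction to $2\times2$ matrices.} Let $\mathfrak l\subseteq\fg$ be the Levi subalgebra with roots $\pm\alpha$. The map $G(\OO)\times(\mathfrak l\otimes\OO)\to\fg_m$ is smooth at the points which concern us, so we may replace $\fg$ by $\mathfrak l$. Let $\eta\in\mathfrak{sl}_2\otimes\OO$ be the $\mathfrak{sl}_2$-component, so that $\delta=-\det\eta$. Let $p(z)$ be as in Lemma \ref{rankoneOp}, add free coefficients to $p$ in degrees $k,\ldots,m$, and put $M=p+\eta$. Up to smooth factors, $\cX_\mu^\alpha$ becomes
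$$\mathcal M=\{M=M_0+M_1z+\cdots+M_mz^m\mid\det M\equiv0\bmod z^k\},$$
where the $M_l$ are $2\times2$ matrices. By Lemma \ref{rankoneOp}(b), $Y$ becomes the locus where $M_0=0$ and $\det M\equiv0\bmod z^{k+1}$.

The $k$ equations of $\mathcal M$ define a jet scheme of the quadric cone, so they cut out codimension $k$ \cite{Mu01}. Applying this to $M/z^2$ shows that the locus $M_0=M_1=0$ has codimension $8-k+\max(k-4,0)\ge4$ in $\mathcal M$. So we may work near a point with $M_0=0$ and $M_1\ne0$. After transposing if necessary, and multiplying by constant invertible matrices, we may assume that the first row of $M_0$ generates the ideal of type $1$ and that the $(1,1)$ entry of $M_1$ is nonzero.

\emph{Step 2: reduction to a toric variety.} Regard the entries $M^{ab}$ of $M$ as polynomials in $z$. \'Etale locally we can write
$$M^{11}=(z-\sw)N^{11},\qquad M^{12}=\sx+(z-\sw)N^{12},\qquad M^{21}=\sy+(z-\sw)N^{21},$$
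with $N^{11}(0)$ invertible. Then
$$\det M=(z-\sw)U-\sx\sy,\qquad\hbox{where}\quad U=N^{11}M^{22}-\sx N^{21}-\sy N^{12}-(z-\sw)N^{12}N^{21}.$$
The coefficients $U_0,\ldots,U_m$ of $U$ can replace those of $M^{22}$ as coordinates. The equations of $\mathcal M$ are $\sx\sy=-\sw U_0$ and $U_{l-1}=\sw U_l$ for $0<l<k$. Put $\sfb=-U_{k-1}$. Up to a smooth factor, $\mathcal M$ is the normal toric variety
$$\sx\sy=\sw^k\sfb,\qquad\hbox{and $Y$ is the point}\quad\sx=\sy=\sw=\sfb=0 .$$
The first row of $M_0$ generates $(\sw,\sx)$ and the first column generates $(\sw,\sy)$.

\emph{Step 3: monomials.} The sections over the regular locus of the bundle of type $l$ are the rational functions which vanish to order at least $l$ along $\sw=\sx=0$ and have no other poles. They form the module
$$\Gamma_l=\mathrm{span}\{\sx^a\sw^c\sfb^{s}\mid a\in\ZZ,\ c\ge0,\ s\ge0,\ a+s\ge0,\ ka+c\ge l\}.$$
The braid $g^{-1}\bar T_{u_\mu}$ carries type $0$ at $Z_{\alpha_j}$ to type $k$ at $Z_\alpha$, and it carries the $n$ other summands of $\cB g$ to type $k-1$. So, by (L0) and (L1),
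$$D'\cong\big(\Gamma_{k+1}/(\sw\Gamma_k+\sx\Gamma_k)\big)^n\qquad\hbox{and}\qquad D\cong\big(\Gamma_{k-1}/(\Gamma_k+(\sy/\sw)\Gamma_k)\big)^n .$$
A monomial of $\Gamma_{k+1}$ lies in $\sw\Gamma_k$ if $c\ge1$. If $c=0$ then $a\ge2$ and it lies in $\sx\Gamma_k$. So $D'=0$. A monomial of $\Gamma_{k-1}$ which is not in $\Gamma_k$ has $ka+c=k-1$, and hence $a\le0$ and $c\ge k-1$. Since $\sy/\sw=\sx^{-1}\sw^{k-1}\sfb$, it lies in $(\sy/\sw)\Gamma_k$ exactly when $s\ge1$. If $s=0$ then $a=0$. So the second quotient is one dimensional, spanned by $\sw^{k-1}$.
\end{proof}

\begin{lemma}\label{depth}
$D'=0$, and every associated prime of $D$ has codimension $3$.
\end{lemma}

\begin{proof}
A prime in the support of $D$ or $D'$ contains $h_\alpha$. If it has codimension at most $2$ then, by \eqref{heights}, it contains no other $h_\beta$, and Lemma \ref{rankone} excludes it. So both supports have codimension at least $3$.

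Let $\fp$ be an associated prime of $D'$. At $\fp$ the module $F'/tF$ has depth at least $\mathrm{codim}\,\fp-1\ge2$, and $L$, which embeds in $F'$, has depth at least $1$. So $D'=L/(F'/tF)$ has positive depth at $\fp$, a contradiction. Thus $D'=0$, and \eqref{defects} gives an exact sequence
\begin{equation}\label{resolution}
0\to t^2F\to tF'\to F'\to F\to D\to0 .
\end{equation}
Hence $D$ has depth at least $\mathrm{codim}\,\fp-3$ at every prime $\fp$.
\end{proof}

\subsection{The degree count}

It remains to exclude associated primes of $D$ which lie over the intersection of two reflecting hyperplanes. We show that $Y$ already accounts for the whole degree of $D$.

In this subsection we keep only the grading by $t$, in which all coordinates have positive degree. The \emph{degree} of a module or a variety of dimension $N$ is the value at $t=1$ of $(1-t)^N$ times its Hilbert series. It is the sum, over the components of dimension $N$, of the generic length times the degree of the component, and these degrees are positive. For $D$ we take $N=d-3$.

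\begin{lemma}[Center of mass]\label{mass}
Set $q=1$ and then $t=1$ in $E_\mu$, and write the result as $\sum_\lambda\theta_\lambda x^\lambda$. Let $\theta=\sum\theta_\lambda$ and $\gamma_\mu=\theta^{-1}\sum\theta_\lambda\lambda$. Then
$$\theta=\frac{\deg\Op_\mu}{\deg\Op_0},\qquad\gamma_\mu=\frac{\rho-v_\mu^{-1}\rho}{d_r},\qquad\hbox{and, for a step,}\quad a_i(\gamma_\mu)=\frac{\hgt(\alpha^\vee)+1}{d_r}.$$
\end{lemma}

\begin{proof}
Every $a_i$ takes the value $1/d_r$ at $\rho/d_r$, and $v_\mu\alpha_i=-\alpha$. So the second formula implies the third. The first two hold for $\mu=0$. In the specialization $T_w$ sends $x^\lambda$ to $x^{w\lambda}$, and $\Omega$ fixes $\rho/d_r$, so they are preserved by $\Omega$.

For a step let $a=\hgt(\alpha^\vee)$. The operator in \eqref{recursion} becomes $s_i+\frac1a$. It multiplies $\theta$ by $\frac{a+1}a$, which is $\deg\Op_{s_i\mu}/\deg\Op_\mu$ by Proposition \ref{blowup}. It moves the center of mass to
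$$\gamma_\mu-\frac a{a+1}\,a_i(\gamma_\mu)\,\alpha_i=\gamma_\mu-\frac a{d_r}\alpha_i=\frac{\rho-s_{\alpha_i}v_\mu^{-1}\rho}{d_r}.\qedhere$$
\end{proof}

Let $Y_0$ be the nonregular locus of $\cX_0^\alpha$, so that $Y_0=Z_\alpha\times z\fg_m$ has dimension $d-3$. Bars denote closures.

\begin{lemma}\label{total}
$\displaystyle\deg D=n\,\theta\,\frac{\hgt(\alpha^\vee)+1}{d_r}\,\deg\overline{Y_0}$.
\end{lemma}

\begin{proof}
Let $E=g^{-1}E_\mu$ and $E'=[\cB g]$. By \eqref{resolution}, \eqref{phi} and the induction hypothesis,
$$\ch D=(1-t)\,\mathbf 1_0\big(E'\,(1+t-R_j)E\big)/\Delta_m .$$
From \eqref{polyrep},
$$R_j\big(E'(1+t-R_j)E\big)=(1-tx^{\alpha_j})(1-tx^{-\alpha_j})\,\Theta,\qquad\hbox{where}\quad\Theta=\frac{(E'-s_jE')(E-s_jE)}{(1-x^{\alpha_j})(1-x^{-\alpha_j})}.$$
Therefore
$$\ch D=\frac{\Delta_0}{\Delta_m}\sum_{v\in W_0/\langle s_j\rangle}v\Big(\frac{\Theta}{(1-t)^{r-1}\prod_{\beta\in\Phi^+,\,\beta\ne\alpha_j}(1-tx^\beta)(1-x^{-\beta})}\Big).$$
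Now $\Theta$ is a linear combination of characters of the Levi subgroup of $P_j$, and at $q=1$ its coefficients have no pole at $t=1$. The right side is the Euler characteristic of the corresponding combination of vector bundles on $(G\times^{P_j}\mathfrak r_j)\times z\fg_m$, where $\mathfrak r_j$ is the solvable radical of $\mathrm{Lie}\,P_j$. The variety $G\times^{P_j}\mathfrak r_j$ maps properly and birationally onto $\overline{Z_{\alpha_j}}$, and $W_0$ carries $\overline{Z_{\alpha_j}}$ to $\overline{Z_\alpha}$. So each vector bundle contributes its rank times $\deg\overline{Y_0}$, and $\deg D=\Theta(1)\deg\overline{Y_0}$, where $\Theta(1)$ is the value at $q=1$, $t=1$, $x=1$.

By \eqref{conj}, $\langle\bar g^{-1}p,\alpha_j^\vee\rangle=\pm a_i(p)$. With \eqref{ndefn} this gives $|\Theta(1)|=n\,\theta\,a_i(\gamma_\mu)$. Since $\deg D\ge0$, Lemma \ref{mass} completes the proof.
\end{proof}

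\begin{lemma}\label{mainpart}
$\displaystyle\deg\overline Y=\theta\,\frac{\hgt(\alpha^\vee)+1}{d_r}\,\deg\overline{Y_0}$.
\end{lemma}

\begin{proof}
Let $\Lambda\subseteq\Op_\mu$ be the linear subspace $h_\alpha=b=0$. Let $\Lambda_0\subseteq\Op_0$ be the closure of the locus $\delta\equiv0\bmod z^2$ in $\Op_0^\alpha$. Both are irreducible of codimension $2$, and $Y_0$ maps to $\Lambda_0$. If $\delta$ has order exactly $2$ then it is congruent modulo $z^{k+1}$ to the square of a polynomial $p$ of degree less than $k$ with $p(0)=0$. So, by Lemma \ref{rankoneOp}, $\Lambda$ maps dominantly to $\Lambda_0$.

By \eqref{finite}, the maps $\overline Y\to\Lambda\times\Aff^e$ and $\overline{Y_0}\to\Lambda_0\times\Aff^e$ are finite, and the targets have dimension $d-3$. Over $\fh^\alpha$ the first map is, on points, the base change of the second. So their general fibers have the same cardinality, and
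$$\deg\overline Y/\deg\overline{Y_0}=\deg\Lambda/\deg\Lambda_0 .$$
The coordinates $h_\alpha$ and $b$ have degrees $1$ and $\hgt(\alpha^\vee)+1$, so $\deg\Lambda=(\hgt(\alpha^\vee)+1)\,\theta\deg\Op_0$.

It remains to see that $\deg\Lambda_0=d_r\deg\Op_0$. If $\alpha=\varphi$, apply Lemma \ref{rankoneOp}(b) to the step from $0$ to $s_00$. It shows that $\Lambda_0$ is cut out by two coordinates, of degrees $1$ and $\hgt(\varphi^\vee)+1=d_r$. The pair $(\Op_0,\Lambda_0)$ depends only on the reflection group $W_0$ and the conjugacy class of $s_\alpha$, so this covers all short roots $\alpha$. The long roots are covered by the same argument with $\fg$ and $\check\fg$ exchanged.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{rankone}, the associated primes of $D$ in $\cX_\mu^\alpha$ contribute $n\deg\overline Y$ to $\deg D$. By Lemmas \ref{total} and \ref{mainpart} this is all of $\deg D$. By Lemma \ref{depth} any other associated prime would make a positive contribution, so there is none. Lemma \ref{rankone} now shows that $b$ kills $D$ at every associated prime. Hence $bD=0$.
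\end{proof}

\subsection{Lifting the intertwiner}

\begin{proof}[End of the proof of Theorem \ref{modules}]
Work in the derived category of bigraded $G$-equivariant modules over $\CC[\cX_\mu][u]$, a ring of dimension $d+1$. By Proposition \ref{blowup}, $\cX_{\mu'}$ is the hypersurface defined by $\psi=b-uh_\alpha$, which has degree $ty$.

Let $K$ be the complex $F'[u]\to F[u]$, in degrees $0$ and $1$. By \eqref{defects} there is a distinguished triangle $tL[u]\to K\to D[u][-1]$. By Proposition \ref{key}, $\psi$ kills $D[u]$. So multiplication by $\psi$ on $K$ factors through $tL[u]$, and we obtain a morphism
$$yK\longrightarrow L[u]\qquad\hbox{which is multiplication by $\psi$ on $H^0$.}$$
Let $F''$ be its cone. Since $\psi$ is a nonzerodivisor on $F'[u]$, and hence on $L[u]$, the cone is a module, and there is an exact sequence
\begin{equation}\label{newmodule}
0\to L[u]/\psi L[u]\to F''\to yD[u]\to0 .
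\end{equation}
In particular $F''$ is supported on $\cX_{\mu'}$, which has dimension $d$.

Consider local cohomology at the origin. The terms of $K$ have depth $d+1$, so the local cohomology of $K[1]$ vanishes in degrees below $d$. Since $D'=0$ we have $L=F'/tF$, so $L[u]$ has depth at least $d$. Therefore $F''$ has depth at least $d$, and is Cohen--Macaulay of dimension $d$.

By \eqref{newmodule}, the restriction of $F''$ to the regular locus is the pullback to $\cX_{\mu'}^\circ$ of $t^{\frac12}\cB T_i^{-1}\bar T_{u_\mu}=t^{\frac12}\cB\bar T_{u_{\mu'}}$. The complement of $\cX_{\mu'}^\circ$ has codimension at least $2$, and so the Cohen--Macaulay module $F''$ equals its sections over $\cX_{\mu'}^\circ$. Thus $F''=t^{\frac12}F_{\mu'}(\cB)$, and $F_{\mu'}(\cB)$ is MCM. Finally, by \eqref{phi} and \eqref{recursion},
$$\ch F''=\frac{(\ch F'-t\,\ch F)-y(\ch F'-\ch F)}{1-y}=\frac1{\Delta_m}\,\phi_\cB\Big(\frac{(R_i-t)-y(R_i-1)}{1-y}E_\mu\Big)=\frac{t^{\frac12}\phi_\cB(E_{\mu'})}{\Delta_m}.$$
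This completes the induction.
\end{proof}

\end{document}
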